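\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{lemma1}{}[section]
\newenvironment{lemma}{\begin{lemma1}{\bf Lemma.}}{\end{lemma1}}
\newenvironment{theorem}{\begin{lemma1}{\bf Theorem.}}{\end{lemma1}}
\newenvironment{proposition}{\begin{lemma1}{\bf Proposition.}}{\end{lemma1}}
\newenvironment{corollary}{\begin{lemma1}{\bf Corollary.}}{\end{lemma1}}
\newenvironment{definition}{\begin{lemma1}{\bf Definition.}}{\end{lemma1}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sHom}{{\mathcal H}om}
\newcommand{\sExt}{{\mathcal E}xt}
\newcommand{\hA}{\widehat{A}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tY}{\widetilde{Y}}
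\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\codim}{codim}

\title{Sums of subvarieties with mild singularities in abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be a divisor with rational singularities and trivial stabiliser in an arbitrary abelian variety.
We show that if $D$ is a sum of two subvarieties of positive dimension, then $D$ is a principal polarisation
and the summands are generic vanishing subschemes. By a theorem of Meng and Popa it is then the theta divisor of a curve or of a cubic threefold.
If one summand is a curve, we obtain a classification for normal subcanonical subvarieties of any codimension.
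Prym varieties of bielliptic curves appear in the list, and show that normality does not suffice in the first statement.
\end{abstract}

\maketitle

\section{Introduction}

The theta divisor of a curve $C$ of genus $g$ is the sum of the Brill-Noether loci $W_d C$ and $W_{g-1-d} C$.
Since Lie and Wirtinger such decompositions have been used to recognise Jacobians (cf. \cite{Lit83}).
The theta divisor of a cubic threefold is also a sum: it equals $S-S$, where $S$ is the Fano surface of lines \cite{CG72}.
These summands are exactly the subvarieties that occur in Debarre's conjecture on minimal cohomology classes \cite{Deb95},
and Pareschi and Popa \cite{PP08} conjectured that no other irreducible theta divisor is a sum.
A Prym variety misses the condition by one dimension: its theta divisor contains, with codimension one, the sum of the Abel-Prym curve
and the Brill-Noether locus $V^2$ \cite{CMLV08}. H\"oring \cite{Hor11} classified the covers for which $V^2$ is reducible
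and found components of minimal class only on Jacobians and intermediate Jacobians of cubic threefolds.

Schreieder proved the conjecture on sums when one summand is a curve \cite{Sch16}.
Summands of minimal class in dimension five were treated in \cite{CMPS18},
and Kr\"amer determined all the summands in the two known examples \cite{Kra20}.
In \cite{Sch17} Schreieder took up the problem without any assumption on the polarisation.
Some condition on the singularities is then necessary, since every simple abelian variety of dimension at least three contains many divisors that are sums.
The natural one is to have rational singularities, which holds for irreducible theta divisors \cite{EL97}.
He showed that for an ample divisor $D=X+Y$ with rational singularities the addition map $X \times Y \to D$ has degree at least $\binom{g-1}{\dim X}$,
and that $D$ is a principal polarisation if equality holds.
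We show that no other polarisation ever occurs.

\begin{theorem} \label{maintheorem}
Let $A$ be an abelian variety of dimension $g$, and let $D \subset A$ be a prime divisor with rational singularities
and trivial stabiliser\footnote{In general $D$ is the pull-back of such a divisor on $A/\Stab(D)$.
The theorem applies to this quotient unless $X$ or $Y$ is mapped to a point, which cannot happen if $D$ is ample.}.
Suppose that $D=X+Y$, where $X$ and $Y$ are subvarieties of positive dimension $d$ and $e$.

a) We have $h^0(A, \sO_A(D))=1$ and $d+e=g-1$.

b) The varieties $X$ and $Y$ have rational singularities, and $\sI_X(D)$ and $\sI_Y(D)$ are GV-sheaves.

c) Either $(A,D)$ is the Jacobian of a smooth curve $C$, and $X$, $Y$ are translates of $\pm W_d C$, $\pm W_e C$;
or $(A,D)$ is the intermediate Jacobian of a smooth cubic threefold, and $X$, $Y$ are translates of $\pm S$.
\end{theorem}

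Our contribution is the proof of a) and b). Statement c) then follows from the classification of generic vanishing subschemes,
which was recently completed by Meng and Popa (Theorem \ref{theoremgv}).
As a consequence, these two theta divisors are the only divisors with rational singularities and trivial stabiliser
that are dominated by a product of varieties of smaller dimension (Corollary \ref{corollaryproducts}).

The proof starts from the fact that $\omega_D$ is a direct summand of the Pontryagin product of the canonical sheaves of $X$ and $Y$.
The Fourier-Mukai transform turns this into a duality between the transforms of these two sheaves.
The duality is twisted by a bundle that is invariant under the kernel of the polarisation, and the Krull-Schmidt theorem shows that this group is trivial.
Transforms of canonical sheaves were used to recognise theta divisors by Hacon and Pardini \cite{HP02},
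and duality for convolution products plays a similar role in Kr\"amer's work on perverse sheaves \cite{Kra20}.

If one summand is a curve, a different method allows us to weaken the condition on the singularities and to treat every codimension.
We call a normal subvariety $Z \subset A$ {\em subcanonical} if $K_Z$ is $\Q$-Cartier and numerically equivalent to the restriction of an ample $\Q$-divisor on $A$.
All normal complete intersections of ample divisors are subcanonical.

\begin{theorem} \label{theoremcurves}
Let $A$ be an abelian variety of dimension $g$, and let $Z \subset A$ be a normal subcanonical subvariety of dimension $2 \leq n \leq g-1$ with trivial stabiliser.
Suppose that $Z=\Gamma+Y$, where $Y$ is a subvariety and $\Gamma$ is a curve that generates $A$.
Let $C$ be the normalisation of $\Gamma$ and $\iota: JC \to A$ the induced homomorphism.
Then, up to translation, one of the following holds:

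a) $\iota$ is an isomorphism and $Z=W_{g-1}C$;

b) $\iota$ is an isogeny, $C$ is hyperelliptic, $n \leq g-2$ and $Z=\iota(W_n C)$;

c) $C$ is a double cover $p: C \to E$ of an elliptic curve, $\iota$ induces an isogeny $JC/p^*JE \to A$, and $Z=\iota(W_n C)$;

d) $\iota$ is an isogeny, $C$ is not hyperelliptic, $n=2$ and $Z=\iota(C-C)$.

In the cases b), c) and d) the singularities of $Z$ are not canonical.
\end{theorem}

The variety $JC/p^*JE$ in c) is dual to the Prym variety of $p$. The images of the $W_n C$ in it are the varieties that appear in \cite{Hor11}
in the description of the components of $V^2$ for bielliptic curves.
We will see in Section \ref{subsectionbielliptic} that the image of $W_{g-1} C$ is always a normal ample divisor.
Thus Theorem \ref{maintheorem} fails for normal divisors in every dimension $g \geq 3$.
Theorem \ref{theoremcurves} also bears on Schoen's problem of deciding which varieties are dominated by products of curves \cite{Sch96}:
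in a simple abelian variety, a complete intersection with rational singularities of dimension and codimension at least two never is (Corollary \ref{corollarydpc}).

We do not classify the normal divisors with non-rational singularities whose summands all have dimension at least two.
Debarre's conjecture itself, where only the class of one subvariety is given, is not addressed here.

\section{Notation} \label{sectionnotation}

We work over $\C$, and varieties are irreducible. Let $A$ be an abelian variety of dimension $g$ and $\hA$ its dual.
For $x \in A$ we write $t_x$ for the translation and $P_x$ for the corresponding line bundle on $\hA$.
The stabiliser of a subvariety $Z$ is $\Stab(Z) := \{ x \in A \ | \ Z+x=Z \}$. A prime divisor with finite stabiliser is ample.
If $Z=X+Y$, then $\Stab(X) \subset \Stab(Z)$.

A subvariety $X \subset A$ of dimension $d$ is {\em nondegenerate} if no non-zero holomorphic $d$-form on $A$ vanishes on the smooth locus of $X$.
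It is {\em geometrically nondegenerate} if this holds for decomposable forms. In the latter case
\begin{equation} \label{nondegenerate}
\dim q(X) = \min (d, \dim B), \qquad \dim (X+Y) = \min (d+\dim Y, g)
\end{equation}
for every surjective homomorphism $q: A \to B$ and every subvariety $Y \subset A$.
The first equality follows from the definition, for the second see \cite[Lemma 5]{Sch17}.

For a coherent sheaf $F$ on $A$ we set $S^i(F) := \{ \alpha \in \hA \ | \ H^i(A, F \otimes \alpha) \neq 0 \}$.
It is a {\em GV-sheaf} if $\codim S^i(F) \geq i$ for all $i$.
Let $\Phi: D^b(A) \to D^b(\hA)$ and $\Psi: D^b(\hA) \to D^b(A)$ be the transforms defined by the Poincar\'e bundle,
so that $\Psi \circ \Phi \simeq (-1)^* [-g]$ \cite{Muk81}. We set
$$
\hF := \Phi \big( R\sHom(F, \sO_A[g]) \big).
$$
This is an anti-equivalence of derived categories. We need the following properties \cite{Muk81, Hac04, PP11, Sch22}.

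(F1) The Pontryagin product $F * G := Rm_*(F \boxtimes G)$, where $m$ is the addition map, has transform $\hF \otimes^L \hG$.
The transforms of $\sO_A$, $\sO_x$ and $(t_x)_* F$ are $\sO_0$, $P_x$ and $\hF \otimes P_x$.

(F2) We have $R\sHom(\hF, \sO_{\hA}) \simeq (-1)^* \Phi(F)$. A sheaf $F$ is a GV-sheaf if and only if $\hF$ is a sheaf.

(F3) If $L$ is an ample line bundle, then $\widehat{L}$ is a vector bundle of rank $h^0(A,L)$.

The next statement was conjectured in \cite{PP08}. Special cases are due to Pareschi and Popa, to Casalaina-Martin, Popa and Schreieder, and to Chen
\cite{PP08, CMPS18, Che26}. We use it only for Theorem \ref{maintheorem}, c) and its two corollaries.

\begin{theorem} \label{theoremgv} {\rm (Meng and Popa \cite{MP26})}
Let $(A, \Theta)$ be an indecomposable principally polarised abelian variety of dimension $g$.
Let $X \subset A$ be a geometrically nondegenerate subvariety of dimension $1 \leq d \leq g-2$ such that $\sI_X(\Theta)$ is a GV-sheaf.
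Then either $(A, \Theta)$ is the Jacobian of a smooth curve $C$ and $X$ is a translate of $\pm W_d C$,
or it is the intermediate Jacobian of a smooth cubic threefold and $X$ is a translate of $\pm S$.
\end{theorem}

\section{Divisors with rational singularities} \label{sectionrational}

Throughout this section $D=X+Y$ is as in Theorem \ref{maintheorem}. We set
$$
L := \sO_A(D), \qquad \chi := h^0(A,L), \qquad M := \widehat{L}.
$$
Let $\pi: \tX \to A$ and $\rho: \tY \to A$ be the maps given by resolutions of $X$ and $Y$, and set
$$
F := \pi_* \omega_{\tX}, \qquad G := \rho_* \omega_{\tY}.
$$
The higher direct images vanish by the Grauert-Riemenschneider theorem.
The situation is symmetric, so every statement about $X$ and $F$ also holds for $Y$ and $G$.

\begin{lemma} \label{lemmanondegenerate}
The variety $X$ is nondegenerate, and $d+e=g-1$.
\end{lemma}

\begin{proof}
If $d=g-1$, then $X+y=D$ for every $y \in Y$, so $Y-Y \subset \Stab(D)$. Thus $d \leq g-2$.
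For general $(x,y)$ the space $T_xX+T_yY$ has dimension $g-1$.
Choose a subvariety $Y' \subset Y$ of dimension $g-1-d$ that is smooth at $y$ and such that $T_yY'$ is a complement of $T_xX$ in this space.
Then $D=X+Y'$. By \cite[Thm.1(1)]{Sch17}, two subvarieties of positive dimensions $d$ and $g-1-d$ whose sum is an ample divisor with rational singularities are nondegenerate.
So $X$ is nondegenerate, and $d+e=g-1$ by \eqref{nondegenerate}.
\end{proof}

\begin{lemma} \label{lemmareflexive}
The transform $\hF$ is a reflexive sheaf with $\End(\hF)=\C$.
The sheaves $\hF \otimes P_x$, $x \in A$, are pairwise non-isomorphic.
\end{lemma}

\begin{proof}
Let $i>0$. By Serre duality and the theorem of Green and Lazarsfeld \cite[Thm.0.1]{GL91},
every irreducible component of $S^i(F)$ is a translate of an abelian subvariety $\widehat{B} \subset \hA$
whose elements are trivial on the general fibre of a fibration of $\tX$ over a base of dimension at most $d-i$.
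The dual surjection $q: A \to B$ contracts these fibres, so $\dim q(X) \leq d-i$. By \eqref{nondegenerate} we get $\dim B \leq d-i$, hence
$$
\codim S^i(F) \geq g-d+i \geq i+2.
$$
By (F2) the transform $\hF$ is a sheaf, and the support of $\sExt^i(\hF, \sO_{\hA})$ has codimension at least $i+2$ for every $i>0$.
Such a sheaf is reflexive \cite[Prop.1.1.10]{HL10}.

The sheaf $F$ is torsion-free of rank one on $X$, so $\End(F)$ is a finite-dimensional subalgebra of $\C(X)$.
Thus $\End(\hF) \simeq \End(F)=\C$.
Finally $\hF \otimes P_x$ is the transform of a sheaf with support $X+x$, and $\Stab(X)$ is trivial.
\end{proof}

The following proposition is the main step.

\begin{proposition} \label{propositionprincipal}
We have $\chi=1$ and $\hF \simeq \hG^\vee \otimes M$. Moreover $\hF$ is locally free on $\hA \setminus \{0\}$.
\end{proposition}

\begin{proof}
Let $\mu: \tX \times \tY \to A$ be the sum map. It is generically finite onto $D$, so $F * G \simeq \mu_* \omega_{\tX \times \tY}$.
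Let $\tau: \widetilde{D} \to D$ be a resolution, and let $f: Q \to \widetilde{D}$ be a morphism lifting $\mu$, where $Q$ is a smooth modification of $\tX \times \tY$.
Pull-back and trace show that $\omega_{\widetilde D}$ is a direct summand of $f_* \omega_Q$.
Since $D$ has rational singularities we have $\tau_* \omega_{\widetilde D} \simeq \omega_D$. Thus $\omega_D$ is a direct summand of $F*G$.

By (F1) and the exact sequence
$$
0 \to \sO_A \to L \to \omega_D \to 0,
$$
the transform of $\omega_D$ is isomorphic to $M$ on $\hA \setminus \{0\}$. So on this open set we have morphisms
$$
M \stackrel{s}{\longrightarrow} \hF \otimes \hG \stackrel{r}{\longrightarrow} M, \qquad r \circ s = \mathrm{id}_M.
$$
In particular $\hF$ and $\hG$ have positive rank. By contraction $s$ and $r$ define morphisms
$$
\hF^\vee \stackrel{s'}{\longrightarrow} \hG \otimes M^\vee \stackrel{r'}{\longrightarrow} \hF^\vee,
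$$
which extend over the origin because these sheaves are reflexive. At the generic point
$$
\tr (r' \circ s') = \tr (r \circ s) = \chi \neq 0.
$$
By Lemma \ref{lemmareflexive} we have $\End(\hF^\vee)=\C$, so $r' \circ s'$ is a non-zero scalar.
Dualising, we see that $\hF$ is a direct summand of $\hG^\vee \otimes M$.

The group $K(L) := \{ x \in A \ | \ t_x^* L \simeq L \}$ has order $\chi^2$, and by (F1) we have $M \otimes P_x \simeq M$ for $x \in K(L)$.
Thus each of the sheaves $\hF \otimes P_x$, $x \in K(L)$, is a direct summand of $\hG^\vee \otimes M$.
By Lemma \ref{lemmareflexive} they are indecomposable and pairwise non-isomorphic.
The Krull-Schmidt theorem for coherent sheaves \cite{Ati56} gives the first of the inequalities
$$
\chi^2 \rk \hF \leq \chi \rk \hG, \qquad \chi^2 \rk \hG \leq \chi \rk \hF,
$$
and the second follows by symmetry. Hence $\chi=1$ and $\rk \hF = \rk \hG$.
A complement of $\hF$ in $\hG^\vee \otimes M$ is torsion-free of rank zero, so it vanishes.

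Near a point of $\hA \setminus \{0\}$, trivialise $M$ and write $s(1)=\sum_{i=1}^N f_i \otimes g_i$.
Then $s'(\varphi)=\sum \varphi(f_i) g_i$, so $s'$ factors through $\sO^{\oplus N}$.
Since $r' \circ s'$ is an isomorphism, $\hF^\vee$ is locally a direct summand of a free sheaf.
Thus $\hF^\vee$ and $\hF=\hF^{\vee\vee}$ are locally free near this point.
\end{proof}

We now transform the isomorphism $\hF \simeq \hG^\vee \otimes M$ back to $A$.

\begin{proposition} \label{propositiongv}
The variety $X$ has rational singularities and $\sI_X(D)$ is a GV-sheaf.
\end{proposition}

\begin{proof}
Set $N := R\sHom(\hG, M)$ and $T := \tau_{\geq 1} N$. By Proposition \ref{propositionprincipal} we have a triangle
$$
(*) \qquad \hF \to N \to T \to \hF[1].
$$
We compute the image of each term under $\Psi$.

{\em The term $\hF$.} By Grothendieck duality $R\sHom(F, \sO_A[g]) \simeq R\pi_* \sO_{\tX}[d]$. Since $g-d=e+1$ we get
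$$
\Psi(\hF) \simeq (-1)^* R\pi_* \sO_{\tX}[-e-1].
$$

{\em The term $N$.} The derived fibre of $\Psi(N)$ at $x \in A$ is
$$
R\Gamma(\hA, N \otimes P_x) \simeq \RHom(\hG, M \otimes P_x) \simeq \RHom((t_x)_* L, G).
$$
The support of $G$ has dimension $e$, so this complex has no cohomology in degree greater than $e$.
By Nakayama's lemma $\sH^i(\Psi N)=0$ for $i>e$.

{\em The term $T$.} By (F2) we have $\sH^i(T) \simeq (-1)^* R^i\Phi(G) \otimes M$ for $1 \leq i \leq e$, and the other cohomology sheaves vanish.
Since $\hG$ is locally free outside the origin, these sheaves are supported at the origin.
We claim that $R^e\Phi(G) \simeq \sO_0$. This sheaf commutes with base change, so its fibre at the origin is $H^e(\tY, \omega_{\tY}) \simeq \C$.
Its restriction to the subscheme of length two given by a non-zero vector $v \in H^1(A, \sO_A)$ has length two if and only if
the cup product $H^{e-1}(\tY, \omega_{\tY}) \to H^e(\tY, \omega_{\tY})$ with $\rho^* v$ is zero.
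By Serre duality this means $\rho^* v=0$, so the $1$-form $\bar v$ would vanish on $Y$.
This is impossible since $Y$ is nondegenerate, and the claim follows.

The functor $\Psi$ is exact on sheaves of finite length and sends $\sO_0$ to $\sO_A$.
Thus $\sH^i(\Psi T)$ is zero for $i>e$, is isomorphic to $\sO_A$ for $i=e$, and is an iterated extension of copies of $\sO_A$ for $i<e$.

The cohomology sequence of the transform of $(*)$ now shows that $R^i \pi_* \sO_{\tX}=0$ for $i>0$,
that $\sH^i(\Psi N) \simeq \sH^i(\Psi T)$ for $i<e$, and that there is an exact sequence
$$
0 \to \sH^e(\Psi N) \to \sO_A \to (-1)^* \pi_* \sO_{\tX} \to 0.
$$
So $\pi_* \sO_{\tX}$ is generated by one global section, which is a constant. Hence $\pi_* \sO_{\tX} = \sO_X$,
the variety $X$ has rational singularities, and $\sH^e(\Psi N) \simeq (-1)^* \sI_X$.

For $y \in A$ set $L_y := (t_y)_* L = \sO_A(D+y)$. For $i<e$ the sheaves $\sH^i(\Psi N) \otimes (-1)^* L_y$ have no higher cohomology.
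The hypercohomology spectral sequence thus gives
$$
H^i(A, \sI_X \otimes L_y) \simeq H^{e+i}(A, \Psi(N) \otimes (-1)^* L_y) \qquad \forall \ i \geq 0.
$$
By (F1) and (F2) we have $\Phi((-1)^* L_y) \simeq M^\vee \otimes P_{-y}$. By the projection formula we obtain
$$
R\Gamma(A, \Psi(N) \otimes (-1)^* L_y) \simeq R\Gamma(\hA, N \otimes M^\vee \otimes P_{-y}) \simeq \RHom(\hG, P_{-y}) \simeq \RHom(\sO_{-y}, G),
$$
which is zero unless $-y \in Y$. The map $y \mapsto L_y \otimes L^{-1}$ is an isomorphism $A \to \hA$.
Therefore all the loci $S^i(\sI_X(D))$ have codimension at least $g-e=d+1$.
For $i>d+1$ they are empty, since then $H^i(A, \sI_X \otimes L_y) \simeq H^{i-1}(X, L_y|_X)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheorem}]
Statement a) follows from Lemma \ref{lemmanondegenerate} and Proposition \ref{propositionprincipal}, and b) is Proposition \ref{propositiongv}.
Since $D$ is irreducible, the principally polarised abelian variety $(A,D)$ is indecomposable.
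The summands are nondegenerate of dimension between $1$ and $g-2$, so Theorem \ref{theoremgv} applies to both.
They belong to the same case, because the intermediate Jacobian of a cubic threefold is not a Jacobian \cite{CG72}.
\end{proof}

\begin{corollary} \label{corollaryproducts}
Let $D \subset A$ be an ample prime divisor with rational singularities.
Suppose that there is a dominant rational map $X_1 \times X_2 \dashrightarrow D$ with $\dim X_i<\dim D$.
Then $D$ is the pull-back under an isogeny of the theta divisor of a curve or of a cubic threefold.
In particular $D$ is singular if $g \geq 4$.
\end{corollary}

\begin{proof}
We can suppose that $X_1$ and $X_2$ are smooth and projective. The map to $A$ is then a morphism,
and by the rigidity lemma it has the form $(x_1,x_2) \mapsto f_1(x_1)+f_2(x_2)$.
Neither $f_i$ is constant, so Theorem \ref{maintheorem} applies to the \'etale quotient $D/\Stab(D)$.
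\end{proof}

Recall that the theta-dual of a subvariety $X$ of a principally polarised abelian variety $(A, \Theta)$ is the set $T(X)=\{ a \in A \ | \ X-a \subset \Theta \}$ \cite{PP08}.

\begin{corollary} \label{corollarythetadual}
Let $(A,\Theta)$ be an indecomposable principally polarised abelian variety of dimension $g$
that is neither a Jacobian nor the intermediate Jacobian of a cubic threefold.
If $X \subset A$ is geometrically nondegenerate and $1 \leq \dim X \leq g-2$, then
$$
\dim X + \dim T(X) \leq g-2.
$$
\end{corollary}

\begin{proof}
Otherwise \eqref{nondegenerate} shows that $\Theta=X+Y$ for a component $Y$ of $-T(X)$ of positive dimension.
The divisor $\Theta$ has rational singularities \cite[Thm.1]{EL97}, so this contradicts Theorem \ref{maintheorem}.
\end{proof}

The bound is attained by Abel-Prym curves, whose theta-dual $V^2$ has codimension three \cite{CMLV08}.

\section{Examples}

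\subsection{Prym varieties of bielliptic curves} \label{subsectionbielliptic}

Let $p: C \to E$ be a double cover of an elliptic curve, where $C$ has genus $g+1 \geq 4$.
Since $p$ is ramified, $p^*: JE \to JC$ is injective and $\Nm p$ has connected fibres. Let
$$
q: JC \to A := JC/p^*JE
$$
be the quotient map. We set $n := g-1$ and $Z := q(W_n C)$, so $Z$ is the sum of $n$ copies of the curve $q(C)$.

\begin{proposition} \label{propositionbielliptic}
The variety $Z$ is a normal ample divisor in $A$. Its singularities are not rational.
\end{proposition}

\begin{proof}
Let $\psi: C^{(n)} \to Z$ be the natural map. Denote by $\theta$ the principal polarisation on $JC$ and by $f$ the class of a fibre of $\Nm p$.
These classes have degree $2$ and $4$ on $p^*JE$.
So $\theta = \frac12 f + (\theta - \frac12 f)$ is the decomposition of the Hermitian form $\theta$ along $p^*JE$ and its orthogonal $\ker \Nm p$.
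The class of $W_nC$ is $\theta^2/2$, and integration along the fibres of $q$ gives
$$
q^* q_* [W_n C] = 2 \theta - f.
$$
Thus $\psi$ is generically finite and $Z$ is an ample divisor.
Modulo any prime, the alternating form $f$ has rank two and $\theta$ is nondegenerate.
Hence $2\theta-f$ is not divisible in $H^2(JC, \Z)$. It follows that $\psi$ is birational and that $q^*[Z]=2\theta-f$.

Let $x$ be the class of $C^{(n-1)}$ in $C^{(n)}$, and let $\Delta$ be half the class of the diagonal. By \cite[VII, VIII]{ACGH85} we have
$$
K_{C^{(n)}} \equiv \theta + x, \qquad \Delta \equiv (2n+1)x-\theta.
$$
Let $H \subset C^{(n)}$ be the prime divisor formed by the divisors that contain a fibre of $p$. It is contracted by $\psi$.
On $C^n$ the class $\Delta+H$ becomes the pull-back of the sum of the diagonals of $E^n$.
The identity $\sum_{i<j} (z_i-z_j)^2 = n \sum z_i^2 - (\sum z_i)^2$ therefore gives $\Delta + H \equiv 2nx-f$.
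So $H \equiv \theta-x-f$, and by adjunction
$$
(*) \qquad \psi^* K_Z \equiv 2 \theta - f \equiv K_{C^{(n)}} + H.
$$
Let $\nu: Z' \to Z$ be the normalisation. We have $\nu^* K_Z = K_{Z'}+B$, where $B$ is the effective divisor defined by the conductor.
Intersecting $(*)$ with the $(n-1)$-th power of an ample class on $A$ shows that $B$ has degree zero.
Thus the hypersurface $Z$ is smooth in codimension one, hence normal.
By $(*)$ and the negativity lemma $H$ has discrepancy $-1$. Since rational Gorenstein singularities are canonical, those of $Z$ are not rational.
\end{proof}

In particular $Z$ is not the pull-back of a theta divisor under an isogeny.

\subsection{Brill-Noether loci on Prym varieties} \label{subsectionprym}

Let $(P, \Theta)$ be the Prym variety of a very general \'etale double cover. It is simple and has Picard number one.
Let $V^r \subset P$, $r \geq 2$, be a Brill-Noether locus of positive dimension such that $V^{r+2}$ is empty.
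Then $V^r$ is smooth \cite{Wel85} and connected \cite{Deb00}. We claim that it is subcanonical.

By Mumford's construction (cf. \cite{dCP95}) there are two maximal isotropic subbundles $\mathcal U$, $\mathcal W$ of an orthogonal bundle on $P$
that meet along $V^r$ in a bundle $\sK$ of rank $r+1$. The conormal bundle of $V^r$ is $\bigwedge^2 \sK$.
On $V^r$ the bundles $\mathcal U/\sK$ and $\mathcal W/\sK$ are dual, so $2c_1(\sK)=c_1(\mathcal U)+c_1(\mathcal W)$.
Thus $K_{V^r}$ is numerically a rational multiple of $\Theta|_{V^r}$.
The multiple is positive, since a proper subvariety of a simple abelian variety is of general type.

\section{Subvarieties with a curve summand} \label{sectioncurves}

\subsection{The ramification divisor}

We keep the notation of Theorem \ref{theoremcurves}. Let $L$ be an ample $\Q$-divisor on $A$ such that $K_Z \equiv L|_Z$.
Since $\Stab(Z)$ is trivial, $Y$ has dimension $e := n-1$, so $1 \leq e \leq g-2$.
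Let $j: C \to A$ be the natural map, $h$ the genus of $C$, and $\Sigma$ the divisor of zeros of $dj$.
Let $\gamma: C \to \PP^{g-1}$ be the Gauss map. Its image $B$ spans $\PP^{g-1}$ because $\Gamma$ generates $A$.
Let $p: C \to C_0$ be the induced map onto the normalisation of $B$. With $k := \deg p$ and $\delta := \deg B$ we have
\begin{equation} \label{gaussdegree}
k \delta = 2h-2-\deg \Sigma.
\end{equation}

We identify homomorphisms of abelian varieties, and their rational multiples, with their differentials. Set
$$
\lambda := - j^* \circ \phi_L \in \Hom(A, JC) \otimes \Q, \qquad u := \lambda \circ \iota, \qquad \varepsilon := p^* \circ \Nm p.
$$
On tangent spaces $\iota$ is surjective and $\lambda$ is injective.
By \cite[Lemma 11.3.1]{BL04} we have $u = \phi_{\theta}^{-1} \circ \phi_{\iota^* L}$, where $\theta$ is the principal polarisation of $JC$.
So $u$ is a self-adjoint endomorphism of $T_0JC$ with non-negative eigenvalues, of rank $g$ and trace $L \cdot \Gamma$.
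The endomorphism $\varepsilon$ is self-adjoint of rank $g(C_0)$, and $\varepsilon^2=k\varepsilon$.

Let $\tY \to Y$ be a resolution and $\mu: C \times \tY \to Z$ the sum map. Let
$$
R := K_{C \times \tY} - \mu^* K_Z
$$
be the ramification divisor. It is a $\Q$-divisor, and it is effective if $Z$ has canonical singularities.
Suppose that a prime divisor is not contracted by $\mu$. Since $Z$ is normal, it is smooth at the general point of the image.
So the coefficient of this divisor in $R$ is the vanishing order of $\bigwedge^n d\mu$ along it.

For general $y \in Y$ let $R_y$ be the restriction of $R$ to $C \times \{y\}$. By the preceding remark its support
is contained in the locus where $d\mu$ is not injective, that is in $\Sigma \cup \gamma^{-1}(\PP(T_yY))$.
A multiple of $\mu^*(K_Z-L|_Z)$ lies in $\Pic^0(C \times \tY) = \Pic^0 C \times \Pic^0 \tY$, so its restriction to $C \times \{y\}$ does not depend on $y$.
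Therefore, after multiplication by a fixed integer, we have
\begin{equation} \label{classofR}
[R_y] = \lambda(y) + \mbox{constant} \quad \mbox{in } \Pic C.
\end{equation}
Moreover
\begin{equation} \label{degreeofR}
\deg R_y = 2h-2-\tr u.
\end{equation}

\begin{lemma} \label{lemmacoordinates}
There is a non-empty analytic open subset $U$ of the smooth locus of $Y$ and an isomorphism
$(t_1, \ldots, t_e): U \to U_1 \times \ldots \times U_e$, where the $U_i$ are disjoint discs in the smooth locus of $B$, with the following properties.

a) The space $\PP(T_yY)$ is spanned by $t_1(y), \ldots, t_e(y)$ and contains no other point of $B$.

b) The map $\gamma$ has $k$ disjoint sections $x_{i1}, \ldots, x_{ik}: U_i \to C \setminus \Sigma$, and
$$
R_y = \Sigma + \sum_{i=1}^e \sum_{\nu=1}^k a_{i\nu} \, x_{i\nu}(t_i)
$$
with constants $a_{i\nu} \in \Q$.

c) If the hypersurface $H_{i\nu} := \{ x=x_{i\nu}(t_i) \} \subset C \times U$ is not contracted by $\mu$, then $a_{i\nu}=1$.
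\end{lemma}

\begin{proof}
Near a general point of $Y$, the points of $R_y$ are holomorphic functions of $y$ and have constant coefficients.
By \eqref{classofR} and the injectivity of $\lambda$, their differentials span the cotangent space of $Y$.
So $e$ of them are local coordinates. Let $t_1, \ldots, t_e$ be their images in $B$.
These points lie in $\PP(T_yY)$, and after shrinking they are local coordinates too. In particular they fill an open subset of $B^e$.

By the general position theorem \cite[III, \S 1]{ACGH85}, $e$ general points of $B$ lie on a hyperplane that is transverse to $B$
and meets it in points any $g-1$ of which are independent. Since $e+1 \leq g-1$, the $t_i$ span $\PP(T_yY)$ and their span contains no further point of $B$.
After shrinking again we get a) and the sections $x_{i\nu}$.

Up to a unit we have $\bigwedge^n d\mu = dj(x) \wedge \bigwedge^e T_yY$. By transversality this vanishes to order one along $H_{i\nu}$, which proves c).
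For $x \in \Sigma$ the divisor $\{x\} \times U$ is not contracted, and the vanishing order along it is that of $dj$. This proves b).
\end{proof}

By \eqref{gaussdegree} and \eqref{degreeofR} we obtain
\begin{equation} \label{degreeequation}
\sum_{i, \nu} a_{i\nu} = k\delta - \tr u.
\end{equation}

\subsection{Contracted indices}

Fix a coordinate on each $U_i$, also denoted by $t_i$. Let $\xi_{i\nu}(t_i) \in T_0JC$ be the derivative of the Abel-Jacobi image of $x_{i\nu}(t_i)$, and set
$$
w_{i\nu} := \iota(\xi_{i\nu}), \qquad v_i := \frac{\partial y}{\partial t_i}.
$$
The vectors $\xi_{i\nu}(t)$, $t \in U_i$, span $T_0JC$, and $\varepsilon(\xi_{i\nu}) = \xi_{i1} + \ldots + \xi_{ik}$.
The vector $w_{i\nu}$ represents the point $t_i \in \PP^{g-1}$. Differentiating \eqref{classofR} gives
\begin{equation} \label{derivative}
\lambda(v_i) = \sum_{\nu=1}^k a_{i\nu} \, \xi_{i\nu}.
\end{equation}

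\begin{lemma} \label{lemmavelocity}
a) The vector $v_i$ depends only on $t_i$ and represents the point $t_i$.

b) The hypersurface $H_{i\nu}$ is contracted by $\mu$ if and only if $v_i=-w_{i\nu}$ on $U_i$.

c) If $w_{i\nu}=w_{i\nu'}$ on $U_i$, then $\nu=\nu'$.
\end{lemma}

\begin{proof}
Since $\lambda$ is injective, \eqref{derivative} shows that $v_i$ depends only on $t_i$.
It lies in the span of $t_1, \ldots, t_e$ for all values of the $t_l$, $l \neq i$.
Each $U_l$ spans $\PP^{g-1}$ and $e \leq g-2$, so $t_i$ is the only point common to these spans. This proves a).

The restriction of $\mu$ to $H_{i\nu} \simeq U$ has partial derivatives $v_i+w_{i\nu}$ and $v_l$, $l \neq i$. So b) follows from a).

In c) the difference $j \circ x_{i\nu} - j \circ x_{i\nu'}$ is constant. This constant stabilises $\Gamma$, hence $Z$, so it is zero.
As $j$ is birational onto $\Gamma$, we get $\nu=\nu'$.
\end{proof}

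\begin{definition}
An index $i \in \{1, \ldots, e\}$ is contracted if one of the hypersurfaces $H_{i\nu}$ is contracted by $\mu$.
\end{definition}

By Lemma \ref{lemmavelocity} this hypersurface is unique. We suppose that it is $H_{i1}$ and set $a_i := a_{i1}$.

\begin{proposition} \label{propositiondichotomy}
a) If $i$ is contracted, then $u = (1-a_i) \, \mathrm{id} - \varepsilon$.

b) If $i$ is not contracted, then $k=1$, $u=\mathrm{id}$ and $v_i=w_{i1}$.
\end{proposition}

\begin{proof}
a) We have $v_i=-\iota(\xi_{i1})$, and $a_{i\nu}=1$ for $\nu>1$. So \eqref{derivative} reads
$$
-u(\xi_{i1}) = \varepsilon(\xi_{i1}) - (1-a_i) \xi_{i1}.
$$
This proves the statement, since the vectors $\xi_{i1}$ span $T_0JC$.

b) Here \eqref{derivative} reads $\lambda(v_i) = \varepsilon(\xi_{i1})$. The vectors $v_i(t)$ span $T_0A$, so $\im u = \im \lambda = \im \varepsilon$.
Taking orthogonals we get $\ker \iota = \ker u = \ker \varepsilon$.
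Since $\varepsilon(\xi_{i\nu})$ does not depend on $\nu$, neither does $w_{i\nu}$.
By Lemma \ref{lemmavelocity}, c) we have $k=1$, hence $\varepsilon=\mathrm{id}$.

Write $v_i=c \, w_{i1}$ with a function $c$ on $U_i$. Then $c \, u(\xi_{i1})=\xi_{i1}$.
As $u$ has finitely many eigenvalues, $c$ is a constant. It is positive, and $u=c^{-1} \mathrm{id}$. It remains to show that $c=1$.

Let $z$ be the image of a general point of $H_{i1}$, where we suppose that $t_i=0$. Then $Z$ is smooth at $z$.
We work in the universal cover of $A$ and set $\varphi := j \circ x_{i1}$.
If the other coordinates are fixed, then $y = c \, \varphi(t_i) + \mbox{constant}$. So $Z$ contains the arc
\begin{align*}
\sigma(s) & = z + \varphi(cs) + c \, \varphi(-s) - (1+c) \varphi(0) \\
& = z + \frac{c^2+c}{2} \varphi''(0) s^2 + \frac{c^3-c}{6} \varphi'''(0) s^3 + O(s^4).
\end{align*}
Since $Z$ is smooth at $z$ and $\sigma(s)-z=O(s^2)$, we have $\sigma(s)-z \in T_zZ + O(s^4)$.
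If $c \neq 1$, the space $T_zZ$ therefore contains $\varphi''(0)$ and $\varphi'''(0)$. It also contains $\varphi'(0)$ and the $v_l$, $l \neq i$.
Since $B$ spans $\PP^{g-1}$ and $e+2 \leq g$, these $e+2$ vectors are independent at a general point. This contradicts $\dim T_zZ=e+1$.
\end{proof}

\section{Proof of Theorem \ref{theoremcurves}}

We use the notation of Section \ref{sectioncurves}. If $u$ is invertible, then $h=g$, the map $\iota$ is an isogeny and $\gamma$ is the canonical map of $C$.

{\em 1st case. Some index is not contracted.}
By Proposition \ref{propositiondichotomy} we have $k=1$ and $u=\varepsilon=\mathrm{id}$, and $a_i=-1$ for every contracted index.
If there are $m$ contracted indices, then \eqref{degreeequation} gives
$$
e-2m = (2g-2)-g = g-2.
$$
Since $e \leq g-2$ we get $m=0$ and $e=g-2$. Thus $v_i=w_{i1}$ for all $i$, so up to translation $Y=\iota(W_{g-2}C)$ and $Z=\iota(W_{g-1}C)$.
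The divisor $\iota^{-1}(Z)$ is normal and connected, hence irreducible.
It is the union of the translates of $W_{g-1}C$ by $\ker \iota$, so $\iota$ is an isomorphism. This is case a).

From now on all the indices are contracted. By Proposition \ref{propositiondichotomy} the $a_i$ are all equal to the same number $a$, and
\begin{equation} \label{allcontracted}
u = (1-a) \, \mathrm{id} - \varepsilon, \qquad e(k-1+a) = k \delta - \tr u.
\end{equation}
Moreover $v_i=-w_{i1}$ for all $i$, so up to translation $Z=\iota(C-W_eC)$.

{\em 2nd case. $u$ is invertible and $C$ is hyperelliptic.}
The curve $-C$ is a translate of $C$, so $Z$ is a translate of $\iota(W_nC)$. If $n=g-1$, we see as before that we are in case a).
Otherwise we are in case b). We have $k=2$, $\delta=g-1$ and $\varepsilon=0$, so \eqref{allcontracted} becomes $(g-e)(1+a)=2$.
In case b) this gives $a<0$.

{\em 3rd case. $u$ is invertible and $C$ is not hyperelliptic.}
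We have $k=1$, $\delta=2g-2$ and $\varepsilon=\mathrm{id}$. By \eqref{allcontracted} we get
$$
u = -a \, \mathrm{id}, \qquad -a = \frac{2g-2}{g-e} \geq 2.
$$
Suppose that $e \geq 2$. We apply Section \ref{sectioncurves} to the decomposition $Z=(-\Gamma)+Y'$ with $Y'=\iota(C-W_{e-1}C)$.
This replaces $\iota$ and $\lambda$ by their negatives, so it does not change $u$.
At a general point $j(x_1)-j(x_2)-\ldots-j(x_e)$ of $Y'$ the tangent space is spanned by the $\gamma(x_i)$, so these points are the coordinates $t_i$.
The derivative with respect to $t_2$ is the velocity of the curve $-\Gamma$, so the index $2$ is not contracted.
Proposition \ref{propositiondichotomy} then gives $u=\mathrm{id}$, a contradiction.
Thus $e=1$ and $a=-2$. This is case d).

{\em 4th case. $u$ is not invertible.}
The endomorphism $u$ acts by $1-a$ on $\ker \varepsilon$ and by $1-a-k$ on $\im \varepsilon$.
It is non-zero and has no negative eigenvalue. So both spaces are non-zero and $a=1-k$.
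It follows that $k \geq 2$, $g(C_0) \geq 1$, $h=g+g(C_0)$ and $\tr u = kg$.
Now \eqref{allcontracted} gives $\delta=g$. By the theorems of Clifford and Riemann-Roch, a curve of degree $g$ that spans $\PP^{g-1}$ has geometric genus at most one.
Hence $E := C_0$ is an elliptic curve and $h=g+1$. By \eqref{gaussdegree} we have $kg \leq 2g$, so $k=2$ and $a=-1$.
On tangent spaces $\ker \iota = \ker u = \im \varepsilon$, so $\iota$ induces an isogeny $JC/p^*JE \to A$.
In particular $-\Gamma$ is a translate of $\Gamma$, and $Z$ is a translate of $\iota(W_nC)$. This is case c).

In the cases b), c) and d) we have found $a<0$. So $R$ is not effective, and the singularities of $Z$ are not canonical. \qed

\begin{corollary} \label{corollarydpc}
Let $A$ be a simple abelian variety of dimension $g$. Let $Z \subset A$ be a subcanonical subvariety with canonical singularities such that $2 \leq \dim Z \leq g-2$.
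Then $Z$ has no curve summand. In particular it is not dominated by a product of curves.
\end{corollary}

\begin{proof}
The group $\Stab(Z)$ is finite and acts freely, so the quotient $Z/\Stab(Z)$ satisfies the same hypotheses.
Every curve generates a simple abelian variety, so the first statement follows from Theorem \ref{theoremcurves}.
As in the proof of Corollary \ref{corollaryproducts}, a subvariety that is dominated by a product of curves is a sum of curves.
\end{proof}

Within this range of dimensions, the corollary applies to complete intersections with rational singularities and to the Brill-Noether loci of Section \ref{subsectionprym}.

\begin{thebibliography}{CMLV08}

\bibitem[ACGH85]{ACGH85} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, {\em Geometry of algebraic curves I}, Springer, 1985.

\bibitem[Ati56]{Ati56} M. Atiyah, On the Krull-Schmidt theorem with application to sheaves, {\em Bull. Soc. Math. France} 84 (1956).

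\bibitem[BL04]{BL04} C. Birkenhake and H. Lange, {\em Complex abelian varieties}, 2nd ed., Springer, 2004.

\bibitem[CMLV08]{CMLV08} S. Casalaina-Martin, M. Lahoz and F. Viviani, Cohomological support loci for Abel-Prym curves, arXiv:0802.3683.

\bibitem[CMPS18]{CMPS18} S. Casalaina-Martin, M. Popa and S. Schreieder, Generic vanishing and minimal cohomology classes on abelian fivefolds, {\em J. Algebraic Geom.} 27 (2018).

\bibitem[Che26]{Che26} Y. Chen, Generic vanishing subschemes of codimension three, arXiv:2609.15391.

\bibitem[CG72]{CG72} H. Clemens and P. Griffiths, The intermediate Jacobian of the cubic threefold, {\em Ann. of Math.} 95 (1972).

\bibitem[dCP95]{dCP95} C. De Concini and P. Pragacz, On the class of Brill-Noether loci for Prym varieties, {\em Math. Ann.} 302 (1995).

\bibitem[Deb95]{Deb95} O. Debarre, Minimal cohomology classes and Jacobians, {\em J. Algebraic Geom.} 4 (1995).

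\bibitem[Deb00]{Deb00} O. Debarre, Th\'eor\`emes de Lefschetz pour les lieux de d\'eg\'en\'erescence, {\em Bull. Soc. Math. France} 128 (2000).

\bibitem[EL97]{EL97} L. Ein and R. Lazarsfeld, Singularities of theta divisors and the birational geometry of irregular varieties, {\em J. Amer. Math. Soc.} 10 (1997).

\bibitem[GL91]{GL91} M. Green and R. Lazarsfeld, Higher obstructions to deforming cohomology groups of line bundles, {\em J. Amer. Math. Soc.} 4 (1991).

\bibitem[Hac04]{Hac04} C. Hacon, A derived category approach to generic vanishing, {\em J. Reine Angew. Math.} 575 (2004).

\bibitem[HP02]{HP02} C. Hacon and R. Pardini, Surfaces with $p_g=q=3$, {\em Trans. Amer. Math. Soc.} 354 (2002).

\bibitem[H\"or11]{Hor11} A. H\"oring, Geometry of Brill-Noether loci on Prym varieties, arXiv:1103.1053.

\bibitem[HL10]{HL10} D. Huybrechts and M. Lehn, {\em The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

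\bibitem[Kr\"a20]{Kra20} T. Kr\"amer, Summands of theta divisors on Jacobians, {\em Compos. Math.} 156 (2020).

\bibitem[Lit83]{Lit83} J. Little, Translation manifolds and the converse of Abel's theorem, {\em Compos. Math.} 49 (1983).

\bibitem[MP26]{MP26} F. Meng and M. Popa, The generic vanishing conjecture and singularities of theta divisors, arXiv:2611.24361 (the version with this title).

\bibitem[Muk81]{Muk81} S. Mukai, Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves, {\em Nagoya Math. J.} 81 (1981).

\bibitem[PP08]{PP08} G. Pareschi and M. Popa, Generic vanishing and minimal cohomology classes on abelian varieties, {\em Math. Ann.} 340 (2008).

\bibitem[PP11]{PP11} G. Pareschi and M. Popa, GV-sheaves, Fourier-Mukai transform, and generic vanishing, {\em Amer. J. Math.} 133 (2011).

\bibitem[Sch22]{Sch22} C. Schnell, The Fourier-Mukai transform made easy, {\em Pure Appl. Math. Q.} 18 (2022).

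\bibitem[Sch96]{Sch96} C. Schoen, Varieties dominated by product varieties, {\em Internat. J. Math.} 7 (1996).

\bibitem[Sch16]{Sch16} S. Schreieder, Theta divisors with curve summands and the Schottky problem, {\em Math. Ann.} 365 (2016).

\bibitem[Sch17]{Sch17} S. Schreieder, Decomposable theta divisors and generic vanishing, {\em Int. Math. Res. Not.} (2017), arXiv:1602.06226.

\bibitem[Wel85]{Wel85} G. Welters, A theorem of Gieseker-Petri type for Prym varieties, {\em Ann. Sci. \'Ecole Norm. Sup.} 18 (1985).

\end{thebibliography}

\end{document}
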